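\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\MinVol}{\operatorname{MinVol}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Characteristic Forms and Minimal Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold of even dimension $n$ with sectional
curvature between $-1$ and $1$. We bound the Euler and Pontryagin forms of $M$
by those of the round sphere and of complex projective space, up to a factor
which is only exponential in $n$. For the Euler form we show that an
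exponential factor cannot be avoided. As an application, the minimal volume of
$S^n$ lies between the volumes of the round spheres of radius $2/5$ and $1$.
\end{abstract}

\section{Introduction}

Chern-Weil theory expresses the characteristic numbers of a closed manifold as
integrals of polynomials in its curvature. It follows that a manifold of
bounded curvature with a non-zero characteristic number cannot have
arbitrarily small volume.

Gromov [G] turned this observation into an invariant. The {\em minimal volume}
$\MinVol(M)$ of a closed $n$-manifold $M$ is the infimum of the volumes of all
metrics on $M$ whose sectional curvature satisfies $|K|\leqslant 1$. There are
inequalities
\begin{equation}
\label{gromov}
\MinVol(M)\geqslant\gamma_n|\chi(M)|,\qquad
\MinVol(M)\geqslant\gamma_{\lambda}|p_{\lambda}[M]|
\end{equation}
for the Euler characteristic and for each Pontryagin number; we let $\gamma_n$
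and $\gamma_{\lambda}$ denote the best possible constants. The minimal volume
is known for surfaces and, by the work of Besson, Courtois and Gallot [BCG],
for hyperbolic manifolds. It vanishes for spheres of odd dimension. For even
$n\geqslant 4$ it is a long-standing question whether $\MinVol(S^n)$ equals
the volume $v_n$ of the unit sphere (see [G] and [Be2], Chapter 11).

Even the order of magnitude of these quantities appears not to have been
known. To bound $\gamma_n$ from below, one compares the Euler form of a metric
with $|K|\leqslant 1$ to that of the unit sphere. Berger [Be1] did this term
by term, and lost a factor of the form $(Cn)^n$. Bourguignon and Karcher [BK]
worked with the eigenvalues of the curvature operator, which reduces the loss
to $(Cn)^{n/2}$; these eigenvalues really can be of size $n$. Ville [V]
obtained sharp inequalities for metrics whose curvature is sufficiently
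pinched. We make no assumption besides $|K|\leqslant 1$, and our aim is to
reduce the loss to $C^n$ with $C$ {\em independent of the dimension}. Such a
factor is the effect on the volume of one fixed dilation.

Our main application determines all the constants in (\ref{gromov}) up to a
dilation of this kind. For $n=2m$ we prove that
\[
\Big(\frac{2}{5}\Big)^{n}\,\frac{v_n}{2}\leqslant\gamma_n\leqslant\frac{v_n}{2},
\qquad
6^{-n}\,\frac{\Vol(\CP^m)}{p_{\lambda}[\CP^m]}\leqslant\gamma_{\lambda}
\leqslant\frac{\Vol(\CP^m)}{p_{\lambda}[\CP^m]},
\]
where $\CP^m$ carries the Fubini-Study metric with $1/4\leqslant K\leqslant 1$.
In particular
\[
(2/5)^n\,v_n\leqslant\MinVol(S^n)\leqslant v_n .
\]
We do not decide whether equality holds on the right. We do show that in high
dimensions no pointwise bound for the Euler form can prove it: there are
curvature tensors with $|K|\leqslant 1$ whose Euler form is exponentially
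larger than that of the sphere.

The proofs use operators of odd degree on an exterior algebra. For a cubic
operator $Q$ one has $Q^*Q\leqslant Q^*Q+QQ^*$, and the terms of degree six
cancel on the right. This device is familiar from the theory of fermions,
where it goes back to Bell [Bel] and Erdahl [E]; it was used more recently by
Hastings and O'Donnell [HO] and by Christiansen [Ch]. We combine it with the
norm that a bound on sectional curvature controls, namely the maximum of a
tensor on unit vectors. The quartic terms which survive the cancellation are
again bounded in this norm. Hence the quantity to be estimated satisfies a
quadratic inequality, and solving it gives the correct order of growth.

Sections \ref{ext} and \ref{curv} review the exterior algebra and the
Riemannian geometry that we need. The two basic estimates are proved in
\S \ref{est}. In \S \ref{euler} we apply them to the Euler form and construct
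the curvature tensors mentioned above. Pontryagin and Chern forms are treated
in \S \ref{pont}. Up to this point every statement concerns a single tangent
space. The consequences for minimal volumes are drawn in \S \ref{minvol}.

\section{Exterior algebra}
\label{ext}

Let $W$ be a real euclidean space with orthonormal basis $e_1,\ldots,e_N$. We
identify $W$ with its dual, and give $\Lambda W$ the inner product for which
the monomials $e_I$ are orthonormal. The corresponding norm is written
$|\cdot|$, and wedge signs are often omitted. If $\phi$ and $\psi$ have
complementary degrees, then $|\phi\psi|\leqslant|\phi|\,|\psi|$ by the
Cauchy-Schwarz inequality.

For a multilinear form $A$ we use a second norm,
\[
\|A\|=\max\{|A(x_1,\ldots,x_k)| : |x_1|=\cdots=|x_k|=1\}.
\]
It does not increase when a unit vector is substituted for one argument. The
Cauchy-Schwarz inequality shows that it also behaves well under contraction of
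{\em one} pair of indices:
\begin{equation}
\label{contract}
\Big\|\sum_a A(e_a,\cdots)\otimes B(e_a,\cdots)\Big\|\leqslant\|A\|\,\|B\|.
\end{equation}
For a $2$-form $b=\sum_{k<l}b_{kl}e_ke_l$, every row of the skew matrix
$(b_{kl})$ has length at most $\|b\|$, so
\begin{equation}
\label{twoform}
|b|^2\leqslant\frac{N}{2}\,\|b\|^2.
\end{equation}

Given $\alpha\in\Lambda W$, let $\eps_{\alpha}$ be left multiplication by
$\alpha$ and $\iota_{\alpha}$ its adjoint. We abbreviate $\eps_{e_i}$,
$\iota_{e_i}$ and $\iota_{e_I}$ to $\eps_i$, $\iota_i$ and $\iota_I$. Then
$\iota_i\eps_j+\eps_j\iota_i=\delta_{ij}$, and $\sum_i\eps_i\iota_i$ acts on
$\Lambda^pW$ as multiplication by $p$. The following is a form of Wick's
rule.

\begin{prop}
\label{wick}
For $\alpha,\beta\in\Lambda^kW$ we have
\[
\iota_{\alpha}\eps_{\beta}=\sum_I(-1)^{k-|I|}\,
\eps_{\iota_I\beta}\,\iota_{\iota_I\alpha},
\]
the sum being over all subsets $I$ of $\{1,\ldots,N\}$.
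\end{prop}
\pf By bilinearity we may take $\alpha=e_Ce_A$ and $\beta=e_Ce_B$, with $A$,
$B$, $C$ disjoint and $|A|=|B|$. The left side is then
$(-1)^{|A|}\prod_{c\in C}(1-\eps_c\iota_c)\,\eps_{e_B}\iota_A$. On the right
only the subsets $I\subset C$ contribute, and they give the expansion of this
product. \eop

We need two cases. For $2$-forms $b$ and $c$,
\begin{equation}
\label{comm}
\iota_b\eps_c-\eps_c\iota_b=\langle b,c\rangle-
\sum_{k,q,l}c_{kl}b_{ql}\,\eps_k\iota_q.
\end{equation}
For a $3$-form $\alpha=\beta$, the terms with $|I|=0$ and $|I|=2$ are negative
semidefinite. Setting $\alpha_a=\iota_a\alpha$, we get
\begin{equation}
\label{three}
|\alpha\phi|^2\leqslant|\alpha|^2|\phi|^2+\sum_a|\iota_{\alpha_a}\phi|^2
\qquad\mbox{for all }\phi\in\Lambda W.
\end{equation}

\section{Curvature and characteristic forms}
\label{curv}

Let $V$ and $E$ be euclidean spaces with orthonormal bases $e_1,\ldots,e_n$
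and $f_1,\ldots,f_r$. We think of them as a tangent space of a Riemannian
manifold and the fiber of a vector bundle with a metric connection. The
curvature is a multilinear form $R$ on $V\times V\times E\times E$, skew in
the first two and in the last two arguments, and $\|R\|$ will always be the
norm of this form. We also regard $R$ as an element of $\Lambda(V\oplus E)$:
\[
R=\sum_{k<l}\Omega_{kl}f_kf_l,\qquad
\Omega_{kl}=\sum_{i<j}R_{ijkl}\,e_ie_j.
\]
If $\Omega_I$ denotes the principal submatrix of $\Omega$ with index set $I$,
then
\begin{equation}
\label{powers}
\frac{R^j}{j!}=\sum_{|I|=2j}\Pf(\Omega_I)\,f_I.
\end{equation}

The {\em Pontryagin forms} are the components of $\det(1+\Omega/2\pi)$, that
is,
\begin{equation}
\label{pdef}
p_j(R)=(2\pi)^{-2j}\sum_{|I|=2j}\Pf(\Omega_I)^2.
\end{equation}
For a partition $\lambda=(\lambda_1,\ldots,\lambda_l)$ with positive parts we
put $p_{\lambda}=\prod_sp_{\lambda_s}$. When $r=n=2m$ and both spaces are
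oriented, define the number $P(R)$ by $\Pf(\Omega)=P(R)\,e_1\cdots e_n$. The
{\em Euler form} is $(2\pi)^{-m}\Pf(\Omega)$, and $|P(R)|=|R^m|/m!$ by
(\ref{powers}).

For the tangent bundle, $E$ is a second copy of $V$ and $R$ is an {\em
algebraic curvature tensor}: it is symmetric in the two pairs of arguments and
satisfies the first Bianchi identity. Our sign convention is that
$K(x\wedge y)=R(x,y,x,y)$ for orthonormal $x$ and $y$. The unit sphere has
\begin{equation}
\label{sphere}
R=-\frac12\Big(\sum_ie_if_i\Big)^2,\qquad P(R)=\frac{n!}{2^m\,m!}=(n-1)!!,
\end{equation}
so the Chern-Gauss-Bonnet theorem for a closed manifold $M$ may be written
\begin{equation}
\label{cgb}
\chi(M)=\frac{2}{v_n}\int_M\frac{P(R)}{(n-1)!!}\,d\!\Vol.
\end{equation}
This holds whether or not $M$ is orientable.

The hypothesis $|K|\leqslant 1$ will enter our upper bounds only through the
next inequality, which is due to Berger and Karcher (see [K]).

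\begin{prop}
\label{berger}
An algebraic curvature tensor with $|K|\leqslant 1$ has $\|R\|\leqslant 4/3$.
\end{prop}
\pf The form $J(x,y;z,w)=\frac12(R(x,z,y,w)+R(y,z,x,w))$ is symmetric in $x,y$
and in $z,w$, and $|J(x,x;z,z)|\leqslant 1$ for unit vectors. A symmetric
bilinear form attains its norm on the diagonal. Using this twice, we get
$\|J\|\leqslant 1$. The Bianchi identity gives
$R(x,y,z,w)=\frac23(J(x,z;y,w)-J(y,z;x,w))$. \eop

\section{Estimating powers of the curvature}
\label{est}

Let $W$ be as in \S \ref{ext}, and let ${\cal A}$ be the space of $4$-linear
forms on $W$ which are skew in the first two and in the last two arguments. To
$A\in{\cal A}$ we attach the degree preserving operator
\[
\wh{A}=\sum_{i<j,\ k<l}A_{ijkl}\,\eps_i\eps_j\iota_l\iota_k
\]
on $\Lambda W$. For example, if $b$ is a $2$-form and $A=b\otimes b$, then
$\wh{A}=\eps_b\iota_b$.

\begin{thm}
\label{operator}
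For every $A\in{\cal A}$, the operator norm of $\wh{A}$ on $\Lambda^pW$ is at
most $\frac{27}{20}\,Np\,\|A\|$.
\end{thm}
\pf We may assume $2\leqslant p\leqslant N$. Let $T$ be the maximum of the
operator norm of $\wh{A}$ on $\Lambda^pW$, taken over all $A\in{\cal A}$ with
$\|A\|\leqslant 1$. Take such an $A$ and write
\[
\wh{A}=\frac12\sum_i\eps_iQ_i,\qquad
Q_i=\sum_j\eps_j\,\iota_{A(e_i,e_j,\cdot,\cdot)}.
\]
For unit vectors $\phi,\psi\in\Lambda^pW$ we have $\sum_i|\iota_i\psi|^2=p$,
and therefore
\begin{equation}
\label{first}
\langle\wh{A}\phi,\psi\rangle^2=
\frac14\Big(\sum_i\langle Q_i\phi,\iota_i\psi\rangle\Big)^2
\leqslant\frac{p}{4}\sum_i|Q_i\phi|^2.
\end{equation}

Fix $i$, and put $Q=Q_i$ and $c_j=A(e_i,e_j,\cdot,\cdot)$. Then
\[
Q^*Q=\sum_j\eps_{c_j}\iota_{c_j}-\sum_{h,j}\eps_h\eps_{c_j}\iota_{c_h}\iota_j,
\qquad
QQ^*=\sum_{h,j}\eps_h\iota_{c_h}\eps_{c_j}\iota_j.
\]
Adding these and using (\ref{comm}), we obtain
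\begin{equation}
\label{anti}
Q^*Q+QQ^*=\sum_j\eps_{c_j}\iota_{c_j}
+\sum_{h,j}\langle c_h,c_j\rangle\,\eps_h\iota_j
-\sum_{h,k,j,q}S_{hkjq}\,\eps_h\eps_k\iota_q\iota_j,
\end{equation}
where $S_{hkjq}=\sum_lA_{ijkl}A_{ihql}$. We bound the three sums on
$\Lambda^pW$ in turn.

The first is the operator attached to $\sum_jc_j\otimes c_j\in{\cal A}$. This
form has norm at most $1$ by (\ref{contract}), so the operator has norm at
most $T$.

The second is the derivation induced by the positive semidefinite matrix
$(\langle c_h,c_j\rangle)$. On a unit vector $v$ the quadratic form of this
matrix equals $|A(e_i,v,\cdot,\cdot)|^2$, which is at most $N/2$ by
(\ref{twoform}). So the second sum has norm at most $Np/2$.

The third is the operator attached to the element of ${\cal A}$ with
components $S_{hkjq}-S_{khjq}-S_{hkqj}+S_{khqj}$. Since $i$ is fixed, only one
pair of indices is contracted in $S$, and $\|S\|\leqslant 1$ by
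(\ref{contract}). So the third sum has norm at most $4T$.

It follows that $|Q\phi|^2\leqslant|Q\phi|^2+|Q^*\phi|^2\leqslant 5T+Np/2$.
Substituting in (\ref{first}) and taking the maximum over $A$, $\phi$ and
$\psi$ gives
\[
T^2\leqslant\frac{Np}{4}\Big(5T+\frac{Np}{2}\Big).
\]
Thus $t=T/(Np)$ satisfies $8t^2\leqslant 10t+1$, and
$t\leqslant(5+\sqrt{33})/8<27/20$. \eop

\noindent
{\bf Remark.} The order $Np$ is correct. If $\omega$ is a standard symplectic
form on $W$ and $A=\omega\otimes\omega$, then $\|A\|=1$, and for even $p$ the
form $\omega^{p/2}$ is an eigenvector of $\wh{A}$ with eigenvalue
$p(N-p+2)/4$.

\medskip

We now estimate the powers of a curvature form. In order to handle products of
Pontryagin forms we allow a direct sum of any number of bundles; the bound
does not depend on this number.

\begin{thm}
\label{power}
Let $V,E_1,\ldots,E_l$ be euclidean spaces of dimension $n$, and let
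$R_s\in\Lambda^2V\otimes\Lambda^2E_s$ satisfy $\sum_s\|R_s\|^2\leqslant 1$.
Set $\Theta=\sum_sR_s$ in $\Lambda(V\oplus E_1\oplus\cdots\oplus E_l)$. Then
\[
|\Theta^j|^2\leqslant j!\,\Big(\frac{35n^3}{32}\Big)^j
\qquad\mbox{for }\ 0\leqslant j\leqslant\frac n4+1.
\]
\end{thm}
\pf Put $t_s=\|R_s\|$ and $\phi=\Theta^j$, for any $j\geqslant 0$. The form
$\phi$ has degree $2j$ in $V$ and total degree $2j$ in the spaces $E_s$. Let
$e_1,\ldots,e_n$ be the basis of $V$. Since
$\iota_i\Theta^{j+1}=(j+1)(\iota_i\Theta)\phi$, we have
\begin{equation}
\label{recursion}
2(j+1)\,|\Theta^{j+1}|^2=\sum_{i=1}^n|\iota_i\Theta^{j+1}|^2
=(j+1)^2\sum_{i=1}^n|(\iota_i\Theta)\phi|^2.
\end{equation}
Fix $i$. We will apply (\ref{three}) to the $3$-form
\[
\alpha=\iota_i\Theta=\sum_{h=1}^n\sum_se_h\,b_{hs},\qquad
b_{hs}=R_s(e_i,e_h,\cdot,\cdot)\in\Lambda^2E_s.
\]
By (\ref{twoform}), $|\alpha|^2\leqslant n\sum_snt_s^2/2\leqslant n^2/2$. The
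index $a$ in (\ref{three}) runs over the basis of $V$ and over the bases of
the $E_s$, and we treat these two ranges separately.

For $a=e_h$ we have $\alpha_a=\sum_sb_{hs}$. Let $D_s$ be the operator which
multiplies a form by its degree in $E_s$, and put
$d_s=\langle D_s\phi,\phi\rangle$, so that $\sum_sd_s=2j|\phi|^2$. The form
$\sum_hb_{hs}\otimes b_{hs}$ on $E_s$ has norm at most $t_s^2$ by
(\ref{contract}). Its operator acts on the tensor factor $\Lambda E_s$ alone,
so Theorem \ref{operator} gives
$\sum_h|\iota_{b_{hs}}\phi|^2\leqslant\frac{27}{20}\,n\,t_s^2d_s$. By the
triangle and Cauchy-Schwarz inequalities,
\begin{equation}
\label{partV}
\sum_{a\in V}|\iota_{\alpha_a}\phi|^2\leqslant
\frac{27}{20}\,n\,\Big(\sum_st_s\sqrt{d_s}\Big)^2
\leqslant\frac{27}{20}\cdot 2nj\,|\phi|^2.
\end{equation}

For $a$ in the basis of $E_s$, the form $\alpha_a$ lives on $V\oplus E_s$. If
$x+y$ and $x'+y'$ are unit vectors with $x,x'\in V$ and $y,y'\in E_s$, then
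\[
\alpha_a(x+y,x'+y')=R_s(e_i,x',a,y)-R_s(e_i,x,a,y').
\]
As a vector indexed by $a$, this has length at most
$t_s(|x'|\,|y|+|x|\,|y'|)\leqslant t_s$. Hence
$\|\sum_{a\in E_s}\alpha_a\otimes\alpha_a\|\leqslant t_s^2$. The space
$V\oplus E_s$ has dimension $2n$, and $\phi$ has degree at most $4j$ in it.
Theorem \ref{operator} now yields
\begin{equation}
\label{partE}
\sum_s\sum_{a\in E_s}|\iota_{\alpha_a}\phi|^2\leqslant
\frac{27}{20}\cdot 8nj\,|\phi|^2.
\end{equation}

Combining (\ref{three}), (\ref{partV}) and (\ref{partE}), we find that
$|\alpha\phi|^2\leqslant\frac n2(n+27j)|\phi|^2$. Equation (\ref{recursion})
becomes $|\Theta^{j+1}|^2\leqslant(j+1)\frac{n^2}{4}(n+27j)|\Theta^j|^2$, and
by induction
\[
|\Theta^j|^2\leqslant j!\,\Big(\frac{n^2}{4}\Big)^j\,\prod_{i=0}^{j-1}(n+27i).
\]
For $1\leqslant j\leqslant n/4+1$ the factors of the last product have
arithmetic mean $n+27(j-1)/2\leqslant 35n/8$. The inequality of the arithmetic
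and geometric means finishes the proof. \eop

\noindent
{\bf Remark.} One could instead bound each term in (\ref{three}) by Yang's
inequality $|\iota_b\phi|^2\leqslant\frac p2|b|^2|\phi|^2$ for $p$-forms $\phi$
[Y]. This uses only euclidean norms, and it loses a factor of order $j$ in
(\ref{recursion}). The resulting bound for the Euler form would have
$(Cn)^{n/4}$ in place of $C^n$. It is Theorem \ref{operator} that removes this
loss.

\section{The Euler form}
\label{euler}

In this section $V$ and $E$ are oriented and of the same dimension $n=2m$.

\begin{thm}
\label{upper}
For every $R\in\Lambda^2V\otimes\Lambda^2E$,
\[
|P(R)|\leqslant\Big(\frac{75}{16}\,\|R\|\Big)^m(n-1)!!.
\]
If $R$ is an algebraic curvature tensor with $|K|\leqslant 1$, then
$|P(R)|\leqslant(5/2)^n(n-1)!!$.
\end{thm}
\pf We may assume $\|R\|=1$. Let $a=\lfloor m/2\rfloor$ and $b=m-a$. The forms
$R^a$ and $R^b$ have complementary degrees in $\Lambda(V\oplus E)$, so Theorem
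\ref{power} with $l=1$ gives
\[
|R^m|^2\leqslant|R^a|^2|R^b|^2\leqslant a!\,b!\,\Big(\frac{35n^3}{32}\Big)^m.
\]
The standard estimates $m!\leqslant e\sqrt m\,(m/e)^m$ and
$\binom ma\geqslant 2^m/(2\sqrt m)$ show that $a!\,b!\leqslant en\,(n/4e)^m$.
Also $(n!)^2\geqslant 2\pi n\,(n/e)^{4m}$. Therefore
\[
\Big(\frac{P(R)}{(n-1)!!}\Big)^2=\frac{4^m|R^m|^2}{(n!)^2}
\leqslant\Big(\frac{35e^3}{32}\Big)^m.
\]
Now $35e^3/32<21.97<(75/16)^2$, which proves the first assertion. The second
follows from Proposition \ref{berger}, as
$\frac{75}{16}\cdot\frac43=\frac{25}{4}$. \eop

It is natural to ask whether $5/2$ can be replaced by $1$, or at least by a
number which tends to $1$ as $n$ grows. The answer is no.

\begin{thm}
\label{lower}
For every even $n$ there is an algebraic curvature tensor $R$ in dimension $n$
with $|K|\leqslant 1$ and
\[
P(R)\geqslant\big(2^{\lfloor n/20000\rfloor}-1\big)(n-1)!!.
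\]
\end{thm}
\pf We may assume $n\geqslant 20000$. We start from a tensor with the same
Euler form as the sphere, and add a random perturbation which respects the
curvature bounds.

Write $V=U\oplus U'$, where $U$ is spanned by $e_1,\ldots,e_m$ and $U'$ by the
remaining basis vectors. Put $g=\sum_{i\leqslant m}e_if_i$,
$g'=\sum_{i>m}e_if_i$ and $R_0=\frac12(g-g')^2$. This is the algebraic
curvature tensor whose curvature operator is $-1$ on $\Lambda^2U$ and
$\Lambda^2U'$, and $+1$ on $U\wedge U'$. Let $\xi$ be a decomposable bivector
of length one, with components $\xi_+\in\Lambda^2U$, $\xi_0\in U\wedge U'$ and
$\xi_-\in\Lambda^2U'$. The sectional curvature of $R_0$ is
\[
K_0(\xi)=|\xi_0|^2-|\xi_+|^2-|\xi_-|^2.
\]
As a matrix, $\xi_0$ has rank at most two, so
$|\xi_0\wedge\xi_0|\leqslant|\xi_0|^2$. From $\xi\wedge\xi=0$ we get
$\xi_0\wedge\xi_0=-2\xi_+\wedge\xi_-$. Thus, with $u=|\xi_+|\,|\xi_-|$,
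\[
1+K_0(\xi)=2|\xi_0|^2\geqslant 4u,\qquad
1-K_0(\xi)=2|\xi_+|^2+2|\xi_-|^2\geqslant 4u.
\]
In other words $|K_0(\xi)|\leqslant 1-4u$; in particular $u\leqslant 1/4$.

Let $w\in\Lambda^2U\otimes\Lambda^2U'$, with norm $\|w\|$ as a multilinear
form on $U\times U\times U'\times U'$. Consider the symmetric bilinear form
$3w(\xi_+,\eta_-)+3w(\eta_+,\xi_-)$ on $\Lambda^2V$, and subtract from it its
totally skew part. The result is an algebraic curvature tensor $R_w$ with
sectional curvature $6w(\xi_+,\xi_-)$. Up to the usual symmetries, its only
non-zero components are
\[
(R_w)_{ijkl}=2w_{ijkl},\qquad (R_w)_{ikjl}=w_{ijkl}
\qquad(i,j\leqslant m<k,l).
\]
As $\xi_+$ and $\xi_-$ are decomposable, the sectional curvature of $R_0+R_w$
satisfies $|K(\xi)|\leqslant 1+(6\|w\|-4)u$. Hence for each integer
$q\geqslant 0$,
\begin{equation}
\label{shell}
\|w\|\leqslant\frac23(q+1)\quad\Longrightarrow\quad|K|\leqslant q+1.
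\end{equation}

Now choose the coefficients $w_{ijkl}$, for $i<j\leqslant m<k<l$, to be
independent centered Gaussian variables of variance $\sigma^2=1/(400m)$, and
set $F=P(R_0+R_w)/(n-1)!!$. We compute the mean of $F$. Write
$R_w=\sum w_{ijkl}\tau_{ijkl}$. The form $\tau_{ijkl}$ is a sum of six terms
$e_If_J$, where $I$ and $J$ are complementary pairs in $\{i,j,k,l\}$. The
terms $e_If_J$ and $e_Jf_I$ have the same coefficient, and the three
coefficients are $2$, $1$ and $-1$. It follows that
\[
\tau_{ijkl}^2=12\,(e_if_i)(e_jf_j)(e_kf_k)(e_lf_l),\qquad
\sum\tau_{ijkl}^2=3g^2g'^2.
\]
All these forms commute. So the odd moments of $R_w$ vanish, and
$\Ex R_w^{2j}=(2j-1)!!\,(3\sigma^2g^2g'^2)^j$. We expand $(R_0+R_w)^m$ using
$g^{m+1}=g'^{m+1}=0$, and divide by the corresponding form for the sphere,
which is $(-\frac12)^m\binom{2m}{m}g^mg'^m$ by (\ref{sphere}). This gives
\[
\Ex F=\sum_{0\leqslant j\leqslant m/2}\binom{m}{2j}(2j-1)!!\,(12\sigma^2)^j
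\binom{2m-4j}{m-2j}\binom{2m}{m}^{-1}.
\]
Every term is positive, and the quotient of central binomial coefficients is
at least $16^{-j}$. Take $j=\lfloor m/10000\rfloor$. Then
$\binom{m}{2j}(2j-1)!!\geqslant(m^2/8j)^j$, so
\[
\Ex F\geqslant\Big(\frac{3\sigma^2m^2}{32j}\Big)^j
=\Big(\frac{3m}{12800j}\Big)^j\geqslant 2^j.
\]

It remains to discard the event $\|w\|>2/3$. The unit spheres of $U$ and $U'$
have $\frac18$-nets with at most $17^m$ points each, and $\|w\|$ is at most
twice the maximum of $|w|$ on quadruples of net points. The value of $w$ on
such a quadruple is Gaussian with variance at most $\sigma^2$. Therefore
\[
\mbox{Prob}(\|w\|>t)\leqslant 2\cdot 17^{4m}e^{-50t^2m}.
\]
If $\frac23q<\|w\|\leqslant\frac23(q+1)$ with $q\geqslant 1$, then
(\ref{shell}) and Theorem \ref{upper} give $|F|\leqslant(13q)^m$. Since
$13\cdot 17^4<e^{14}$, the event $\|w\|>2/3$ contributes at most
\[
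\sum_{q\geqslant 1}2\,\big(13\cdot 17^4\,q\,e^{-22q^2}\big)^m
\leqslant\sum_{q\geqslant 1}2e^{-8qm}<1
\]
to $\Ex|F|$. Hence $F\geqslant 2^j-1$ for some $w$ with $\|w\|\leqslant 2/3$.
By (\ref{shell}) with $q=0$, the tensor $R=R_0+R_w$ has $|K|\leqslant 1$.
\eop

\section{Pontryagin and Chern forms}
\label{pont}

We turn to the other characteristic forms. Let $n=4k$. The model is now
$\CP^{2k}$, with the Fubini-Study metric normalized by
$1/4\leqslant K\leqslant 1$. For a partition $\lambda$ of $k$ we have
\begin{equation}
\label{cp}
\Vol(\CP^{2k})=\frac{(4\pi)^{2k}}{(2k)!},\qquad
p_{\lambda}[\CP^{2k}]=\prod_s\binom{2k+1}{\lambda_s}
\geqslant 2^k\prod_s\Big(\frac{k}{\lambda_s}\Big)^{\lambda_s}.
\end{equation}

\begin{thm}
\label{pontthm}
Let $R$ be an algebraic curvature tensor in dimension $n=4k$ with
$|K|\leqslant 1$. Then for every partition $\lambda$ of $k$,
\[
|p_{\lambda}(R)|\leqslant 6^n\,\frac{p_{\lambda}[\CP^{2k}]}{\Vol(\CP^{2k})}.
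\]
\end{thm}
\pf Let ${\bf I}=(I_1,\ldots,I_l)$ run over the sequences of subsets of
$\{1,\ldots,n\}$ with $|I_s|=2\lambda_s$, and put
$\omega_{\bf I}=\prod_s\Pf(\Omega_{I_s})$. These forms have the middle degree
$2k$ in $\Lambda V$. By (\ref{pdef}),
\[
|p_{\lambda}(R)|=(2\pi)^{-2k}\Big|\sum_{\bf I}\omega_{\bf I}^2\Big|
\leqslant(2\pi)^{-2k}\sum_{\bf I}|\omega_{\bf I}|^2.
\]

Take $l$ copies $E_1,\ldots,E_l$ of $E$, and let
$R_s\in\Lambda^2V\otimes\Lambda^2E_s$ be the copy of
$\frac34\sqrt{\lambda_s/k}\;R$. By Proposition \ref{berger}, Theorem
\ref{power} applies to $\Theta=\sum_sR_s$. The component of $\Theta^k/k!$
which has degree $2\lambda_s$ in each $E_s$ is
$\prod_sR_s^{\lambda_s}/\lambda_s!$. Computing its norm with (\ref{powers}),
we get
\[
\Big(\frac{9}{16}\Big)^k\prod_s\Big(\frac{\lambda_s}{k}\Big)^{\lambda_s}
\sum_{\bf I}|\omega_{\bf I}|^2\leqslant\frac{|\Theta^k|^2}{(k!)^2}
\leqslant\frac{(70k^3)^k}{k!}.
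\]
Together with (\ref{cp}) and $k!\,(2k)!\geqslant(4k^3/e^3)^k$, this gives
\[
|p_{\lambda}(R)|\,\frac{\Vol(\CP^{2k})}{p_{\lambda}[\CP^{2k}]}
\leqslant\Big(\frac{32}{9}\Big)^k\frac{(70k^3)^k}{k!\,(2k)!}
\leqslant\Big(\frac{560e^3}{9}\Big)^k.
\]
Finally, $560e^3/9<1250<6^4$. \eop

There is a similar comparison for Chern forms, in which the model is a
projectively flat bundle. The natural hypothesis is a bound on the curvature
in the sense of Griffiths. Du [D] has shown that the Chern forms of a
Griffiths positive bundle need not be positive; the next statement shows that
their size is nevertheless controlled.

\begin{cor}
\label{chern}
Let $\omega$ be a positive $(1,1)$-form on a complex manifold of dimension
$d$, and let $(H,h)$ be a hermitian holomorphic vector bundle of rank $r$ with
curvature $F$. Assume that
$-\omega\leqslant\frac{i}{2\pi}h(Fv,v)\leqslant\omega$ for all unit vectors
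$v\in H$. Then for every partition $\lambda$ of $d$,
\[
\pm\prod_sc_{\lambda_s}(H,h)\leqslant
10^d\,\prod_s\binom{r}{\lambda_s}\;\omega^d.
\]
\end{cor}
\pf Work at a point, with the metric for which $\omega=\sum_ie_{2i-1}e_{2i}$.
A real $(1,1)$-form between $-\omega$ and $\omega$ takes values in $[-1,1]$ on
pairs of unit vectors $x,y$. So the hermitian matrix $\frac{i}{2\pi}F(x,y)$
has operator norm at most $1$. In a unitary frame,
$\prod_sc_{\lambda_s}(H,h)$ is a sum of $\prod_s\binom{r}{\lambda_s}$ products
of principal minors of $\frac{i}{2\pi}F$. Each product equals
$\det(\frac{i}{2\pi}F')$, where $F'$ is a block diagonal $d\times d$ matrix
whose blocks are principal submatrices of $F$. This determinant is the Euler
form of the underlying real curvature form $R'$ of rank $2d$, and
$\|R'\|\leqslant 2\pi$. By Theorem \ref{upper} it has norm at most
$(75/16)^d(2d-1)!!\leqslant 10^d\,d!=10^d|\omega^d|$. \eop

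\section{Minimal volumes of spheres and projective spaces}
\label{minvol}

We can now integrate the estimates of the last two sections. Recall that
$\gamma_n$ is the infimum of $\MinVol(M)/|\chi(M)|$ over the closed
$n$-manifolds with $\chi(M)\neq 0$. Likewise $\gamma_{\lambda}$ is the infimum
of $\MinVol(M)/|p_{\lambda}[M]|$ over the closed oriented manifolds with
$p_{\lambda}[M]\neq 0$.

\begin{thm}
\label{main}
Let $M$ be a closed manifold of even dimension $n$.

\noindent
{\em (a)} We have
\[
\MinVol(M)\geqslant\Big(\frac25\Big)^n\,\frac{v_n}{2}\,|\chi(M)|,
\qquad\mbox{and}\qquad
\Big(\frac25\Big)^n\leqslant\frac{2\gamma_n}{v_n}\leqslant 1.
\]
{\em (b)} If $M$ is oriented, $n=4k$ and $\lambda$ is a partition of $k$, then
\[
\MinVol(M)\geqslant 6^{-n}\,\frac{\Vol(\CP^{2k})}{p_{\lambda}[\CP^{2k}]}\,
|p_{\lambda}[M]|,
\qquad\mbox{and}\qquad
6^{-n}\leqslant\gamma_{\lambda}\,\frac{p_{\lambda}[\CP^{2k}]}{\Vol(\CP^{2k})}
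\leqslant 1.
\]
\end{thm}
\pf Give $M$ any metric with $|K|\leqslant 1$. Equation (\ref{cgb}) and
Theorem \ref{upper} show that
\begin{equation}
\label{chivol}
|\chi(M)|\leqslant\Big(\frac52\Big)^n\,\frac{2\Vol(M)}{v_n}.
\end{equation}
This proves the lower bounds in (a). Those in (b) follow in the same way from
Theorem \ref{pontthm}, since $p_{\lambda}[M]=\int_Mp_{\lambda}(R)$. The upper
bounds come from the examples $M=S^n$ and $M=\CP^{2k}$. \eop

\begin{cor}
\label{spheres}
For every even $n$,
\[
(2/5)^n\,v_n\leqslant\MinVol(S^n)\leqslant v_n.
\]
If $M$ is a real, complex or quaternionic projective space of even dimension
$n$, then $\frac12(2/5)^nv_n\leqslant\MinVol(M)\leqslant 2^nv_n$. In all these
cases $\sqrt n\,\MinVol^{1/n}$ lies between two positive absolute constants.
\end{cor}
\pf We have $\chi(S^n)=2$ and $\chi(M)\geqslant 1$, which gives the lower
bounds. The symmetric metric on $M$ can be scaled so that
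$1/4\leqslant K\leqslant 1$, and then $\Vol(M)\leqslant 2^nv_n$ by Bishop's
inequality. Stirling's formula gives $v_n^{1/n}\sim\sqrt{2\pi e/n}$. \eop

Because the base of the exponential in (\ref{chivol}) is fixed, volume
comparison leads to statements in which the dimension plays no role.

\begin{cor}
\label{diam}
Let $M$ be a closed connected Riemannian manifold of even dimension $n$ and
diameter $D$, with $|K|\leqslant 1$. Then
$|\chi(M)|\leqslant(\frac52\sinh D)^n$. In particular $\chi(M)=0$ whenever
$D\leqslant 3/8$.
\end{cor}
\pf By Bishop's inequality,
\[
\Vol(M)\leqslant v_{n-1}\int_0^D\sinh^{n-1}t\,dt
\leqslant\frac{v_{n-1}}{n}\,\sinh^nD.
\]
Here $v_{n-1}/n$ is the volume of the euclidean unit $n$-ball, which is at
most the volume $v_n/2$ of a hemisphere. Now apply (\ref{chivol}), and note
that $\sinh(3/8)<2/5$. \eop

We have made no attempt to optimize the numbers $2/5$ and $6$. By Theorem
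\ref{lower}, however, no pointwise bound for the Euler form that is valid for
all algebraic curvature tensors with $|K|\leqslant 1$ can bring the first of
them arbitrarily close to $1$. The exact value of $\MinVol(S^n)$ for even
$n\geqslant 4$ remains open.

\begin{thebibliography}{BCG}

\bibitem[Bel]{Bel} J. S. Bell, {\em On a conjecture of C. N. Yang},
Phys. Lett. {\bf 2} (1962), 116.

\bibitem[Be1]{Be1} M. Berger, {\em On the characteristic of positively-pinched
Riemannian manifolds}, Proc. Nat. Acad. Sci. U.S.A. {\bf 48} (1962),
1915--1917.

\bibitem[Be2]{Be2} M. Berger, {\em A Panoramic View of Riemannian Geometry},
Springer, 2003.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, {\em Entropies et
rigidit\'es des espaces localement sym\'etriques de courbure strictement
n\'egative}, Geom. Funct. Anal. {\bf 5} (1995), 731--799.

\bibitem[BK]{BK} J.-P. Bourguignon and H. Karcher, {\em Curvature operators:
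pinching estimates and geometric examples}, Ann. Sci. \'Ecole Norm. Sup. (4)
{\bf 11} (1978), 71--92.

\bibitem[Ch]{Ch} M. R. Christiansen, {\em Hilbert-Schmidt estimates for
fermionic 2-body operators}, Comm. Math. Phys. {\bf 405} (2024).

\bibitem[D]{D} Y.-H. Du, {\em Griffiths positivity does not imply positivity
of the top Chern form}, arXiv:2610.05931.

\bibitem[E]{E} R. M. Erdahl, {\em Representability}, Int. J. Quantum Chem.
{\bf 13} (1978), 697--718.

\bibitem[G]{G} M. Gromov, {\em Volume and bounded cohomology}, Publ. Math.
IH\'ES {\bf 56} (1982), 5--99.

\bibitem[HO]{HO} M. B. Hastings and R. O'Donnell, {\em Optimizing strongly
interacting fermionic Hamiltonians}, Proc. 54th ACM Symposium on Theory of
Computing, 2022.

\bibitem[K]{K} H. Karcher, {\em A short proof of Berger's curvature tensor
estimates}, Proc. Amer. Math. Soc. {\bf 26} (1970), 642--644.

\bibitem[V]{V} M. Ville, {\em Sur le volume des vari\'et\'es riemanniennes
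pinc\'ees}, Bull. Soc. Math. France {\bf 115} (1987), 127--139.

\bibitem[Y]{Y} C. N. Yang, {\em Concept of off-diagonal long-range order and
the quantum phases of liquid He and of superconductors}, Rev. Mod. Phys.
{\bf 34} (1962), 694--704.

\end{thebibliography}

\end{document}
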